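\documentclass[a4paper,10pt]{article}
\usepackage{amsfonts,amsthm,amssymb,amsmath}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{tm}{Theorem}[section]
\newcommand{\ZZ}{\mathbb{Z}} \newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}} \newcommand{\CC}{\mathbb{C}}
\newcommand{\VV}{\mathbb{V}} \newcommand{\Mon}{\mathbf{Mon}}
\newcommand{\fg}{\mathfrak{g}} \newcommand{\fz}{\mathfrak{z}}
\newcommand{\fu}{\mathfrak{u}} \newcommand{\fv}{\mathfrak{v}}
\newcommand{\fm}{\mathfrak{m}} \newcommand{\fl}{\mathfrak{l}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cO}{\mathcal{O}} \newcommand{\cP}{\mathcal{P}}
\newcommand{\Ad}{\operatorname{Ad}} \newcommand{\ad}{\operatorname{ad}}
\newcommand{\rank}{\operatorname{rank}} \newcommand{\codim}{\operatorname{codim}}

\title{Arithmeticity of monodromy groups with many moduli and
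subvarieties of non-compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a polarized integral variation of Hodge structure with $d$ moduli whose
algebraic monodromy group is $\QQ$-simple. If the Lie algebra of this group contains a
rational nilpotent element $N\ne0$ with $\rank\ad N\le 2d$, then the monodromy group is
arithmetic. In a non-compact simple Shimura variety of any type, this applies to every Hodge
generic subvariety whose dimension is at least the codimension of the Baily-Borel boundary.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
In \cite{GS}, Griffiths and Schmid asked whether the monodromy group $\Mon$ of a family of
projective varieties is arithmetic, that is, commensurable with the group of integral points
of its Zariski closure. The Zariski closure is the Picard-Vessiot group of the Picard-Fuchs
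system, and it can often be computed. This was done by Beukers and Heckman for ${}_{n+1}F_n$
in \cite{BH}, and by Goto and Koike for Lauricella's $F_C$ in \cite{GK}, where the question of
arithmeticity was raised again with hyperelliptic curves as the model. In this paper we give a
sufficient condition for arithmeticity which involves nothing but the Zariski closure, as a
group over $\QQ$, and the number of moduli.

Some condition is necessary, as the examples of Deligne and Mostow \cite{DM}, Nori \cite{No},
and Brav and Thomas \cite{BrT} show. Positive answers have been obtained family by family, for
instance for hyperelliptic curves \cite{AC}, hypersurfaces \cite{Be}, cyclic coverings of the
line \cite{Ve2} and many hypergeometric equations \cite{SV}. The proofs start from explicit
vanishing cycles or monodromy matrices. For an arbitrary Hodge generic subvariety of a simple
Shimura variety one knows that $\Mon$ is Zariski dense (\cite{An}) and large $\ell$-adically
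(\cite{Ba}), but subgroups of infinite index can have these properties. The work closest to
ours is that of Grushevsky, Mondello, Salvati Manni and Tsimerman \cite{GMST}, who proved
that a Hodge generic subvariety of $\mathcal{A}_g$ of dimension at least $g$ is never compact.

Let $d$ be the rank of the period map, and assume that the identity component of
$\overline{\Mon}$ is $\QQ$-simple. We prove that {\it $\Mon$ is arithmetic if
$2d\ge\rank\ad N$ for some rational nilpotent element $N\neq0$ of its Lie algebra}
(Theorem \ref{main}). For example, $N$ may be the logarithm of a local monodromy. No
assumption is made on the weight, but the inequality turns out to force the period map into
a Shimura variety $S=\Lambda\backslash D$. So the substance of the result is a theorem of
Lefschetz type: {\it if $S$ is simple and non-compact, and its Baily-Borel boundary has
codimension $c$, then the fundamental group of a desingularization of any Hodge generic
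subvariety of dimension at least $c$ has image of finite index in $\Lambda$}
(Theorem \ref{main2}). This holds for all types, including the exceptional ones, over all
totally real fields and division algebras. There is no hypothesis on singularities or normal
bundles, and $c$ is often of the order of $\sqrt{\dim S}$. For unitary groups of signature
$(p,q)$ over an imaginary quadratic field we have $\dim S=pq$ and $c=p+q-1$. Thus $n$ moduli
suffice in rank $n+1$, which are the numbers of Lauricella's $F_D$
(Corollary \ref{cor-unitary}).

The proof has three parts. In Section 2, we show that a Zariski dense subgroup of $\Lambda$
is arithmetic if it has more than a certain critical number of independent elements in the
center of a unipotent radical (Theorem \ref{group}). This rests on the theorem of Raghunathan
and Venkataramana, which asks for a lattice in the whole radical. In Section 3, we show that
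many cusps have a large stabilizer in $\Mon$ (Proposition \ref{full}). Here we intersect with
special subvarieties and apply the Ax-Schanuel theorem, an idea taken from \cite{ACZ},
\cite{KU} and \cite{GMST}. Finally we prove that local monodromies always reach the critical
number (Theorem \ref{cone}), by applying Stokes' theorem to a truncated Eisenstein series of
differential forms. This is an analytic counterpart of the fact that the top Chern class of the
Hodge bundle on $\mathcal{A}_g$ is supported on the boundary (\cite{EG}).

The last subsection contains examples. The bound $c$ cannot be replaced by $c-1$ in general.
Our method says nothing on compact Shimura varieties, and the Calabi-Yau varieties of
\cite{GK} have too few moduli for Theorem \ref{main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Zariski dense subgroups of arithmetic groups}
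\subsection{Rational boundary components}
Let $G$ be a connected adjoint $\QQ$-simple group of $\QQ$-rank $s\ge1$ whose symmetric space
$D$ is Hermitian, and let $\check D$ be the compact dual. We fix a neat arithmetic subgroup
$\Lambda\subset G(\QQ)^+$ and a $\Lambda$-stable lattice $\fg_\ZZ$ in the Lie algebra $\fg$.
For $\xi\in\fg_\CC$, the value at $x\in\check D$ of the corresponding holomorphic vector field
is written $\xi x$.

The roots of a maximal $\QQ$-split torus are $\pm2e_i$, $\pm e_i\pm e_j$ and possibly
$\pm e_i$ $(1\le i,j\le s,\ i\ne j)$. Let $h_1,\dots,h_s$ be the basis dual to
$e_1,\dots,e_s$, and put
\[
u=\dim\fg_{2e_i},\qquad m=\dim\fg_{e_i+e_j}\ \ (i\ne j),\qquad \nu_r=u+m(r-1).
\]
For $1\le r\le s$, the eigenspaces of $h_1+\dots+h_r$ for the eigenvalues $-2,\dots,2$ give
\[
\fg=\fz_r^-\oplus\fv_r^-\oplus\fl_r\oplus\fv_r\oplus\fz_r .
\]
The last three terms form the Lie algebra of a maximal parabolic $\QQ$-subgroup $Q_r=L_rU_r$,
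with $\fu_r=\fv_r\oplus\fz_r$. Let $G_r$ be the group generated by $\exp\fz_r$ and
$\exp\fz_r^-$. Let $M_r$ be the product of those $\QQ$-simple factors of the centralizer of
$\fz_r$ in $L_r$ which are not compact over $\RR$. It commutes with $G_r$.

When $r$ is fixed, we use the ordered index set $\{1,\dots,r,\infty\}$. For $i,j\le r$ we put
$\fg_{ij}=\fg_{e_i+e_j}$. We denote by $\fg_{i\infty}=\fg_{\infty i}$ the weight space of
$h_1,\dots,h_r$ of weight $e_i$, and by $\fg_{\infty\infty}=\fm_r$ the Lie algebra of $M_r$.
Each sum $\sum_{i'\le i,\,j'\le j}\fg_{i'j'}$ is stable under $B_r=Q_1\cap\dots\cap Q_r$.

\begin{prop}[\cite{BoT}, \cite{BB}, {\cite[Chapter III]{AMRT}}]\label{structure}
{\rm (1)} The $L_r$-module $\fz_r$ is irreducible over $\QQ$. If $\fv_r\ne0$, then $\fv_r$ is
also irreducible, $\fl_r$ acts faithfully on it, and $[\fv_r,\fv_r]=\fz_r$.
\\
{\rm (2)} Every non-zero rational element of a root space lies in an $\mathfrak{sl}_2$-triple
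whose neutral element is the coroot. In particular $m\ge u$ if $s\ge2$.
\\
{\rm (3)} There are a point $x_0\in D$, whose Cartan involution maps $h_i$ to $-h_i$, and real
elements $E_i\in\fg_{2e_i}$ with the following properties. The orbit $F_r=M_r(\RR)^+x_0$ is a
totally geodesic complex submanifold, isomorphic to the boundary component of $Q_r$. The orbit
$C_r$ of $E=E_1+\dots+E_r$ under $(L_r\cap G_r)(\RR)^+$ is an open self-dual cone in
$\fz_{r,\RR}$. For $\ell$ in this group we have
$\ell x_0=\exp(\sqrt{-1}(\Ad(\ell)E-E))x_0$, and
\[
U_r(\RR)\times C_r\times F_r\longrightarrow D,\qquad (n,\Ad(\ell)E,x)\mapsto n\ell x
\]
is a real analytic isomorphism.
\\
{\rm (4)} The complex spans $T_{ij}$ of $\fg_{ij}x_0$ $(i\le j)$ give an orthogonal
decomposition of $T_{x_0}D$. For $j\le r$, the dimensions $m_{ij}=\dim T_{ij}$ satisfy
$m_{jj}=u$, $m_{ij}=m$ $(i\le r,\ i\ne j)$ and $\sum_i m_{ij}=c$, where
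\[
c=\dim D-\dim F_1=u+\tfrac12\dim\fv_1
\]
is the codimension of the Baily-Borel boundary of $\Lambda\backslash D$.
\\
{\rm (5)} If $s\ge2$, then $M_1$ is $\QQ$-simple, and its root spaces are those of $G$ whose
roots do not involve $e_1$.
\end{prop}

If $\dim F_1>0$, then $\fv_1\neq0$, and (1) gives
\begin{equation}\label{eq-mv}
[\fm_1,\fv_1]=\fv_1,\qquad [\fv_1,\fv_1]=\fz_1 .
\end{equation}

Let $\cP$ be the manifold of $G(\RR)^+$-conjugates of $Q_1$. We call its rational members
{\it cusps}. They are dense in $\cP$ and conjugate under $G(\QQ)^+$. For $P\in\cP$, we write
$\fz_P$, $\fu_P$ and $P^\flat$ for the objects corresponding to $\fz_1$, $\fu_1$ and $M_1U_1$.
By the Bruhat decomposition, a cusp has $\fz_P=\Ad(n)\fg_{\pm2e_j}$ for some $j$ and some
rational $n$ in the standard maximal unipotent subgroup. If the sign is $+$, we say that $P$ has
{\it type $j$}. We can then take
\begin{equation}\label{eq-type}
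n=\exp(\xi_1+\dots+\xi_{j-1}),\qquad \xi_i\in\fg_{e_i-e_j}.
\end{equation}
We have $\fz_P\subset\fz_r$ exactly when $P$ has type at most $r$, and these cusps form the
$Q_r(\QQ)$-orbit of $Q_1$. Their spaces $\fz_P$ span $\fz_r$ by Proposition
\ref{structure} (1). This is still true for those lying in a given neighborhood of $Q_1$ in
$\cP$, because the rational points near $1$ are Zariski dense in $Q_r$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Unipotent subgroups and arithmeticity}
Let $\Gamma\subset\Lambda$ be Zariski dense in $G$. For the Lie algebra $\mathfrak n$ of a
unipotent $\QQ$-subgroup, we denote by $\mathfrak n^\Gamma$ the Lie algebra of the Zariski
closure of $\Gamma\cap\exp\mathfrak n$. Every rational element of $\mathfrak n^\Gamma$ has a
non-zero multiple whose exponential lies in $\Gamma$. We call a cusp $P$ {\it full} if
$\Gamma\cap P^\flat$ is Zariski dense in $P^\flat$.

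\begin{prop}[\cite{Ra}, \cite{Ve1}; see {\cite[Proposition 4.10]{BM}}]\label{RV}
In a $\QQ$-simple group of real rank at least two, arithmetic subgroups of the unipotent
radicals of two opposite proper parabolic $\QQ$-subgroups, if they lie in a common arithmetic
group, generate a subgroup of finite index in it.
\end{prop}

The next lemma is proved by a commutator argument of the kind used in \cite{Ra} and \cite{Ve1}.

\begin{lem}\label{center}
If $\fz_r^\Gamma=\fz_r$ and $\dim\fz_r\ge2$, then $\Gamma$ has finite index in $\Lambda$.
\end{lem}
\begin{proof}
The $\QQ$-simple factors of $G_r$ are normalized by $L_r$, so $G_r$ is $\QQ$-simple by
Proposition \ref{structure} (1). Its symmetric space is the tube domain over $C_r$, which has
rank at least two. Consider the elements $n\in U_r(\QQ)$ for which $nQ_r^-n^{-1}$ is
$\Gamma$-conjugate to $Q_r$, where $Q_r^-$ is the opposite group. They are Zariski dense in
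$U_r$. For each of them, $\Gamma$ contains an arithmetic subgroup of $nG_rn^{-1}$ by Proposition
\ref{RV}. If $\fv_r=0$, then $G_r=G$ and the proof is complete.

Assume $\fv_r\ne0$, and let $R$ be the identity component of the Zariski closure of
$\Lambda\cap L_r\cap G_r$. By the theorem of Borel and Harish-Chandra, this arithmetic group is
a lattice in the subgroup of $(L_r\cap G_r)(\RR)$ which preserves volume on $\fz_r$. That
subgroup is transitive on $C_r/\RR_{>0}$, so it is not compact, and $R\ne1$. Moreover $R$ is
normalized by $L_r(\QQ)$, hence by $L_r$.

Take $n,n'$ as above. For $g$ in an arithmetic subgroup of $R$, the element
$(ngn^{-1})(n'gn'^{-1})^{-1}$ lies in $\Gamma\cap U_r$, and its class in $\fv_r$ is
$(1-g)(\bar n-\bar n')$. These classes span $[\operatorname{Lie}R,\fv_r]$, which equals $\fv_r$
by Proposition \ref{structure} (1). Hence $\fu_r^\Gamma=\fu_r$. We conclude by Proposition
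\ref{RV}, applied to $Q_r$ and an opposite $\Gamma$-conjugate.
\end{proof}

\begin{lem}\label{allfull}
If $\dim\fz_r^\Gamma>\nu_r$, then $r\ge2$ and every cusp is full.
\end{lem}
\begin{proof}
We have $r\ge2$ since $\dim\fz_1=\nu_1$. Fix a cusp $P$, and put
\[
\fb_g=\Ad(g)\fz_r^\Gamma\cap\operatorname{Lie}P^\flat\qquad(g\in G(\CC)).
\]
For $g$ in a dense Zariski open set, the pair $(P,\Ad(g)\fz_r)$ is conjugate to $(Q_1,\fz_r^-)$.
Now
\[
\fz_r^-\cap(\fm_1+\fu_1)=\bigoplus_{2\le i\le j\le r}\fg_{-e_i-e_j}
\]
has codimension $\nu_r$ in $\fz_r^-$ and meets $\fu_1$ trivially. So $\fb_g\not\subset\fu_P$ for
such $g$. Let $G^\circ$ be the open set of those $g$ for which $\dim\fb_g$ is moreover minimal,
and let $\fb$ be the span of the $\fb_g$ for $g\in G^\circ$. Since $PG^\circ=G^\circ$, the space
$\fb$ is stable under $P$. By Proposition \ref{structure} (5) and \eqref{eq-mv}, it equals
$\operatorname{Lie}P^\flat$.

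The subspace $\fb_g$ depends algebraically on $g\in G^\circ$, so $\fb$ is already spanned by the
$\fb_\gamma$ with $\gamma\in\Gamma\cap G^\circ$. Each of these is spanned by logarithms of
unipotent elements of $\Gamma\cap P^\flat$. Therefore $P$ is full.
\end{proof}

\begin{tm}\label{group}
{\rm (1)} If $\dim\fz_r^\Gamma\ge\nu_r$, then $\fz_P^\Gamma=\fz_P$ for every full cusp $P$ with
$\fz_P\subset\fz_r$.
\\
{\rm (2)} If $\dim\fz_r^\Gamma>\nu_r$, then $\Gamma$ has finite index in $\Lambda$.
\end{tm}
\begin{proof}
For a given $G$, (1) implies (2): by Lemma \ref{allfull} and (1) we get $\fz_r^\Gamma=\fz_r$, and
Lemma \ref{center} applies. We prove (1) by induction on $s$. It is trivial for $r=1$. Let
$r\ge2$. We may take $P=Q_1$, and we assume $\fz_1^\Gamma\ne\fz_1$.

Note that $[\xi,\fv_1]=\fz_1$ for every rational $\xi\in\fv_1\setminus\{0\}$. Otherwise a
non-zero rational $\zeta\in\fz_1^-$ is orthogonal to $[\xi,\fv_1]$ for the Killing form. Then
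$[\zeta,\xi]=0$, contrary to Proposition \ref{structure} (2). Since $P$ is full, $\fu_1^\Gamma$ is
an ideal of $\fu_1$. It follows that $\fu_1^\Gamma\subsetneq\fz_1$, and so
$\dim\fu_1^\Gamma<u\le m$.

Consequently the image of $\fz_r^\Gamma$ in $\fm_1$ has dimension greater than
$\nu_r-m=\nu_{r-1}$. The image $\bar\Gamma$ of $\Gamma\cap P^\flat$ in $M_1$ is Zariski dense.
By (2) for the adjoint group of $M_1$, it is arithmetic, and we have $s-1\ge r-1\ge2$. Hence
$H^1(\bar\Gamma,\fv_{1,\RR})=0$, because the first cohomology of an irreducible lattice of higher
rank vanishes for every finite-dimensional representation (\cite[Chapter IX]{Ma}).

As $\fu_1^\Gamma\subset\fz_1$, the image of $\Gamma\cap P^\flat$ in $M_1\ltimes\fv_1$ is the graph
of a cocycle $\bar\Gamma\to\fv_1$. It is therefore conjugate to a subgroup of $M_1$. This is
impossible for a full cusp.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
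\section{Monodromy of period maps}
\subsection{Period maps}
Let $\VV$ be a polarized integral variation of Hodge structure on a smooth connected complex
quasi-projective variety $X$. Let $\Mon$ be its monodromy group, and let $d$ be the generic rank
of its period map. The identity component $\overline{\Mon}^0$ is a semisimple $\QQ$-group.

\begin{tm}\label{main}
Assume that the Lie algebra $\fg$ of $\overline{\Mon}^0$ is simple over $\QQ$, and contains a
rational nilpotent element $N\ne0$ with $\rank\ad N\le2d$. Then $\Mon$ is arithmetic.
\end{tm}

\begin{tm}\label{main2}
Let $G,D,\Lambda$ and $c$ be as in Section 2, and let $f:X\to S=\Lambda\backslash D$ be a morphism
with $\dim f(X)\ge c$. Assume that the image $\Gamma$ of $\pi_1(X)$ in $\Lambda$ is Zariski dense
in $G$ {\rm(}equivalently, that $f(X)$ is Hodge generic{\rm)}. Then $\Gamma$ has finite index in
$\Lambda$.
\end{tm}

We first reduce Theorem \ref{main} to Theorem \ref{main2}. Let $G$ be the adjoint group of
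$\overline{\Mon}^0$. After passing to a finite \'etale covering of $X$, the period map takes values
in $\Lambda\backslash D$, where $\Lambda$ is neat and $D$ is an orbit of $G(\RR)^+$ (\cite{An}).
At this stage $D$ need not be Hermitian. Let $\cO\subset D$ be a $d$-dimensional submanifold
which is a local image of the period map.

\begin{prop}[\cite{MPT}, \cite{BaT}]\label{AS}
Let $x\in\cO$ be Hodge generic. For every irreducible algebraic subvariety $Y\subset\check D$
through $x$, we have
\begin{equation}\label{eq-AS}
\dim_x(\cO\cap Y)\le\max(0,\ d-\codim Y).
\end{equation}
\end{prop}

This is the Ax-Schanuel theorem. Indeed, $G$ is $\QQ$-simple, so the period map contracts every
proper weakly special subvariety through a Hodge generic point.

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{main2}]
Let $F^\bullet$ be the Hodge filtration of $\fg_\CC$ at a Hodge generic point $x\in\cO$. Suppose
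that $F^2\ne0$. Then $F^2$ contains a highest root vector $e$ of a simple factor $\fg'$ of
$\fg_\CC$. Its orbit $\mathcal N$ is the minimal nilpotent orbit of $\fg'$, of dimension $2\mu$,
say. Let $\mathcal E$ be the part of the orbit $G(\CC)(x,e)\subset\check D\times\mathcal N$ which
lies over $\cO$. It has dimension $d+k$ with $k\ge1$.

Tangent vectors of $\mathcal E$ at $(x,e)$ have the form $(\xi x,[\xi,e])$ with $\xi\in F^{-1}$.
For two of them we have $[\xi,\xi']\in F^{-1}$ by integrability, so $[\xi,\xi']$ is orthogonal to
$e$. The same holds at every point of $\mathcal E$. Thus the symplectic form of $\mathcal N$
pulls back to zero, and the fibers of $\mathcal E\to\mathcal N$ have dimension at least $d+k-\mu$.
The fiber over $e$ is $\cO\cap Y$, where $Y$ is the orbit of $x$ under the centralizer of $e$, and
$\codim Y=2\mu-k$. So \eqref{eq-AS} gives $d\le\mu-k$. But $N$ has a non-zero component in
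$\fg'$, whence $2d\ge\rank\ad N\ge2\mu$. This is a contradiction.

Therefore $F^2=0$. Hence $D$ is Hermitian symmetric, and the period map is algebraic by Borel's
theorem. The existence of $N$ gives $s\ge1$. A rational conjugate $N'$ of $N$ has a non-zero
component $\xi$ in $\fz_1$, and $\xi=\lim_{t\to\infty}t^{-2}\Ad(t^{h_1})N'$. By Proposition
\ref{structure} (2) we obtain $2c=\rank\ad\xi\le\rank\ad N\le2d$, and Theorem \ref{main2} applies.
\end{proof}

From now on we are in the situation of Theorem \ref{main2}. A dominant morphism of smooth
varieties maps $\pi_1$ onto a subgroup of finite index, so we may assume $\dim F_1>0$. We replace
$X$ by a general linear section of dimension $c$ of an affine open subset. By the Lefschetz
theorem (\cite{GM}) this does not change $\Gamma$. Thus we assume that {\it $\dim X=c$ and $f$ is
generically finite onto its image}. Let $\tilde f:\tilde X\to D$ be the lift to the universal
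covering.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Stabilizers of cusps}
We identify $\cO$ with an open subset of $\tilde X$, and fix a Hodge generic point $x_*\in\cO$.
Totally geodesic complex submanifolds of $D$ are open in algebraic subvarieties of $\check D$.
Those of a given dimension which meet a given compact set form a compact family, and the local
dimension of an intersection is upper semicontinuous. After shrinking $\cO$ around $x_*$, we may
therefore assume that
\begin{equation}\label{eq-generic}
\text{\eqref{eq-AS} holds for all $x\in\cO$ and all totally geodesic complex $Y\ni x$.}
\end{equation}

For $P=Q_1$, let $\Phi_P:D\to U_1(\RR)\times C_1$ be the projection given by Proposition
\ref{structure} (3). For other $P\in\cP$ we define it by conjugation. Its fibers are totally
geodesic complex submanifolds of codimension $c$. By \eqref{eq-generic}, $\Phi_P|_\cO$ has discrete
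fibers. Its source and target have real dimension $2c$, so it is a local diffeomorphism on a
non-empty open set.

Let $P$ be a cusp, which we may take to be $Q_1$. Let $D^1$ be the symmetric space of $G_1$. For
$n\in U_1(\QQ)$, the set
\[
D_n=\Phi_P^{-1}(n\exp\fz_{1,\RR}\times C_1)\cong D^1\times F_1
\]
is an orbit of $n(G_1M_1)(\RR)^+n^{-1}$. It has codimension $c-u$, and $\Phi_P$ restricts on it to
the first projection. Let $\Lambda^1$ and $\Lambda^2$ be the intersections of $\Lambda$ with
$nG_1(\RR)^+n^{-1}$ and $nM_1(\RR)^+n^{-1}$. Since $U_1(\QQ)$ is dense in $U_1(\RR)$, we can find
$n$ and $x\in\cO\cap D_n$ such that $\Phi_P|_\cO$ is a local diffeomorphism at $x$. Then $x$ gives
a smooth point of the algebraic variety
\[
X\times_S(\Lambda^1\backslash D^1\times\Lambda^2\backslash F_1).
\]
Let $Z_x$ be the smooth locus of the component through this point. It has dimension $u$, and
$Z_x\to\Lambda^1\backslash D^1$ is \'etale at $x$. The group $\pi_1(Z_x)$ maps into
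$\Delta=\Gamma\cap(\Lambda^1\times\Lambda^2)$.

\begin{lem}\label{leaf}
{\rm (1)} The projection of $\tilde f(\tilde X)\cap D_n$ to $D^1$ is dense.
\\
{\rm (2)} The image of $\pi_1(Z_x)$ is Zariski dense in $nG_1M_1n^{-1}$.
\end{lem}
\begin{proof}
(1) The image $\Lambda'$ of $\pi_1(Z_x)$ in $\Lambda^1$ has finite index, and $Z_x$ dominates
$\Lambda'\backslash D^1$. The image of the universal covering $\tilde Z_x$ in $D^1$ is
$\Lambda'$-invariant, hence dense.

(2) Let $H$ be the identity component of the Zariski closure. The image of $\tilde Z_x$ lies in
$Y=H(\RR)^+x$, which is a totally geodesic complex submanifold (\cite{An}, \cite{Mo}). Since
$\dim_x(\cO\cap Y)\ge u>0$, we have $\codim Y\le c-u$ by \eqref{eq-generic}. So $Y=D_n$. Thus $H$
contains all non-compact real factors of $nG_1M_1n^{-1}$. Being defined over $\QQ$, it is the
whole group.
\end{proof}

\begin{prop}\label{full}
If $M_1$ is $\QQ$-simple, there is a non-empty open set $\cP^\circ\subset\cP$ in which every cusp
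is full.
\end{prop}
\begin{proof}
As $P$ runs through $\cP$, the tangent spaces at $x_*$ to the fibers of $\Phi_P$ form an orbit of
the maximal compact subgroup $K$ fixing $x_*$, in a Grassmannian of $T_{x_*}D$. Such a space is an
extreme eigenspace of an element of $\operatorname{Lie}K$, namely of the compact generator of the
corresponding $\mathfrak{sl}_2$. So its stabilizer in $K_\CC$ is parabolic, and the orbit is a
complex projective variety. It is not a point, because $\fl_1$ contains no non-zero ideal of
$\fg_\RR$. Hence it meets the Pl\"ucker hyperplane of subspaces which are not transversal to $\cO$.

We obtain a fiber which meets $\cO$ non-transversally at $x_*$. By \eqref{eq-generic} the
intersection point is isolated, and so its multiplicity is at least two. Every nearby translate
of this fiber meets $\cO$ in at least two points, counted with multiplicity. By Sard's theorem,
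for all $P$ in a non-empty open set $\cP^\circ$, there are two disjoint open subsets of $\cO$ which
$\Phi_P$ maps diffeomorphically onto the same open set.

Let $P\in\cP^\circ$ be a cusp, say $P=Q_1$. For a Zariski dense set of $n\in U_1(\QQ)$, we find
points $x_1\ne x_2$ of $\cO\cap D_n$ with the same image in $D^1$, at which $\Phi_P|_\cO$ is a
local diffeomorphism. We claim that $\Delta\cap\Lambda^2\ne1$.

Otherwise $\Delta$ is the graph of a homomorphism $\Lambda'\to\Lambda^2$, where
$\Lambda'\subset\Lambda^1$ has finite index. Let $Z$ be the smooth locus of the component through
$(x_1,x_2)$ of the fiber product of $Z_{x_1}$ and $Z_{x_2}$ over $\Lambda'\backslash D^1$. The two
maps $\tilde Z\to F_1$ are equivariant for the same representation $\pi_1(Z)\to\Lambda^2$, whose
image is Zariski dense by Lemma \ref{leaf} (2). So each simple ideal of $\Ad(n)\fm_{1,\CC}$ is an
irreducible local system with two structures of polarized complex variation of Hodge structure.
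They differ by a shift of degrees (\cite[1.13]{De}). The shift is zero because the Hodge numbers
are symmetric. Hence the two maps coincide, and $x_1=x_2$. This contradiction proves the claim.

The group $\Delta\cap\Lambda^2$ is infinite and normal in $\Delta$. By Lemma \ref{leaf} (2), it is
Zariski dense in $nM_1n^{-1}$. Thus the Zariski closure of $\Gamma\cap P^\flat$ contains
$nM_1n^{-1}$ for a Zariski dense set of $n$, and therefore for all $n\in U_1$. By \eqref{eq-mv}, it
is $P^\flat$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Local monodromy}
We extend $f$ to a morphism $\bar X\to\bar S$, where $\bar S$ is a smooth projective toroidal
compactification and $\bar X$ is smooth and projective with normal crossing boundary. Near a
point of $\bar X$, take coordinates $q_\alpha=\exp(2\pi\sqrt{-1}z_\alpha)$ $(1\le\alpha\le c)$ in
which the boundary is a union of coordinate hyperplanes, and put
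$y_\alpha=\operatorname{Im}z_\alpha$. A {\it sector} is a region
\[
0\le\operatorname{Re}z_\alpha\le1,\qquad y_1\ge\dots\ge y_c\ge y_0,
\]
for some ordering of the coordinates and a sufficiently large $y_0$, together with a lift to
$\tilde X$. Finitely many sectors cover $X$ up to a set of measure zero.

Toric coordinates on $\bar S$ pull back to monomials times units. So, after conjugating the data
of Section 2 by an element of $G(\QQ)^+$ depending on the sector, we have
\begin{equation}\label{eq-orbit}
\tilde f(z)=\exp\Big(\sum_\alpha z_\alpha N_\alpha\Big)\psi(q),\qquad
N_\alpha\in\overline{C_r},\qquad N_1+\dots+N_\alpha\in C_{r_\alpha}
\end{equation}
(\cite[Chapter III]{AMRT}). Here $0\le r_1\le\dots\le r_c=r$, $C_0=\fz_0=0$ and
$\exp N_\alpha\in\Gamma$. The map $\psi$ is holomorphic near $q=0$, with values in
$\exp(\fz_{r,\CC})D$.

\begin{tm}\label{cone}
For every cusp $P_0$, there are a sector and an index $\beta$ such that
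\[
\fz_{P_0}\subset\fz_{r_\beta},\qquad \dim\langle N_1,\dots,N_\beta\rangle\ge\nu_{r_\beta}.
\]
\end{tm}

The proof needs four lemmas. We give $D$ the metric defined by the Killing form. For a cusp $P$,
define $H_P(x)>0$ by requiring that $H_P(x)^{-u}$ is the covolume of $\fz_P\cap\fg_\ZZ$ for the
Hodge norm $\|\cdot\|_x$. By Proposition \ref{structure} (4), the normal space $T_P(x)$ to the
fiber of $\Phi_P$ is the complex span of $\fu_Px$. Let $\Omega_P$ be the pull back of its volume
form under the orthogonal projection. It is a non-negative $(c,c)$-form on $D$. We put
\[
\omega_P=H_P^c\;\iota_{\nabla\log H_P}\Omega_P .
\]
These definitions are equivariant under $\Lambda$.

\begin{lem}\label{closed}
The form $\omega_P$ is closed, $\nabla\log H_P$ has constant length, and $dH_P\wedge\omega_P$ is
a positive multiple of $\Omega_P$.
\end{lem}
\begin{proof}
Let $P=Q_1$. We have $H_P(px)=\det(\Ad p|\fz_1)^{1/u}H_P(x)$ for $p\in P(\RR)^+$. The group of
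rational characters of $P$ has rank one. Hence the differential of this character is proportional
to the Killing pairing with $h_1$, and $\nabla\log H_P$ is a constant multiple of the Euler field
of $C_1$. For the same reason, evaluation on $h_1$ gives
$\det(\Ad p|\fu_1)=\det(\Ad p|\fz_1)^{c/u}$.

Let $v$ be the product of the invariant volume forms of $U_1(\RR)$ and $C_1$. The forms
$\Phi_P^*v$ and $H_P^c\Omega_P$ are pointwise proportional, and they transform by the same character
of the transitive group $P(\RR)^+$. So their ratio is constant. The Euler field preserves $v$, and
therefore $d\omega_P=0$. The last assertion follows from $dH_P\wedge\Omega_P=0$.
\end{proof}

We now fix a sector. Implied constants depend only on the sector. Put
\[
\eta_i=y_{\min\{\alpha\,:\,r_\alpha\ge i\}}\quad(1\le i\le r),\qquad \eta_\infty=1,\qquad
a=\prod_{i=1}^r\eta_i^{h_i/2}.
\]
Then $\eta_1\ge\dots\ge\eta_r\ge1$.

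\begin{lem}\label{siegel}
We have $\tilde f(z)=bax_0$, where $b$ stays in a compact subset of $B_r(\RR)^+$.
\end{lem}
\begin{proof}
This is clear for $r=0$, with $B_0=G$. Let $r\ge1$. The domain $\exp(\fz_{r,\CC})D$ is homogeneous
under $\exp(\fz_{r,\CC})(M_rU_r)(\RR)^+$. So \eqref{eq-orbit} gives
\[
\tilde f(z)=g\exp(\sqrt{-1}(Y-E))x_0,\qquad Y=\sum y_\alpha N_\alpha+O(1)\in\fz_{r,\RR},
\]
with $g$ bounded in $(M_rU_r)(\RR)^+$. The components $Y_{ij}\in\fg_{ij}$ of $Y$ satisfy
\begin{equation}\label{eq-Y}
Y_{ij}=O(\eta_j)\quad(i\le j),\qquad \Ad(a^{-1})Y\ \text{stays in a compact subset of}\ C_r .
\end{equation}
The first property follows from $N_\alpha\in\fz_{r_\alpha}$, and it shows that $\Ad(a^{-1})Y$ is
bounded. For the second, note that in the order defined by $\overline{C_r}$ we have
\[
c\sum_\alpha y_\alpha N_\alpha\ \ge\ \sum_\alpha y_\alpha(N_1+\dots+N_\alpha)\ \ge\
\epsilon\sum_i\eta_iE_i
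\]
for some $\epsilon>0$, and that the term $O(1)$ is absorbed when $y_0$ is large.

We diagonalize $Y$ by elimination, for $k=r,r-1,\dots,2$ in turn. By \eqref{eq-Y},
$\eta_k^{-1}Y_{kk}$ stays in a compact subset of the open cone containing $E_k$ in
$\fg_{kk,\RR}$. So $\ad Y_{kk}:\fg_{e_i-e_k}\to\fg_{ik}$ has an inverse of norm $O(\eta_k^{-1})$.
We find bounded $\xi_i\in\fg_{e_i-e_k}$ $(i<k)$ with $[\xi_i,Y_{kk}]=-Y_{ik}$. The element
$n=\exp\sum\xi_i$ kills the components $Y_{ik}$. It changes $Y_{ij}$ by $O(\eta_k)$ for $i,j<k$,
and does not change the other components. Since $a^{-1}na$ is bounded, \eqref{eq-Y} is preserved.

At the end $Y$ is diagonal, and equals $\Ad(\ell a)E$ with $\ell$ bounded and centralizing
$h_1,\dots,h_r$. Proposition \ref{structure} (3) now gives the assertion.
\end{proof}

\begin{lem}\label{count}
There is $H_0\ge1$ such that, for $x=\tilde f(z)$, every cusp with $H_P(x)\ge H_0$ has a type
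$j\le r$. The sum over those of type $j$ satisfies
\[
\sum_P H_P(x)^c\ll\eta_j^c\,\log(2\eta_j)\prod_{i<j}(\eta_i/\eta_j)^{m/2}.
\]
\end{lem}
\begin{proof}
Since $a^{-1}ba$ is bounded, $\|\xi\|_x$ is comparable with $\|\Ad(a^{-1})\xi\|_{x_0}$. If
$H_P(x)\ge H$, Minkowski's theorem gives a non-zero $\xi\in\fz_P\cap\fg_\ZZ$ with
$\|\xi\|_x\ll1/H$. Write $\xi=\Ad(n)\xi'$ with $\xi'\in\fg_{\pm2e_j}$. Then $\xi'$ is a root
component of $\xi$, so it is a non-zero element of a fixed lattice. For $H\ge H_0$ large, this
forces the sign $+$, $j\le r$ and $H\ll\eta_j$.

In the notation of \eqref{eq-type}, the components of $\xi$ in $\fg_{jj}$ and $\fg_{ij}$ $(i<j)$
are $\xi'$ and $[\xi_i,\xi']$. They determine $P$ by Proposition \ref{structure} (2). They have
size $O(\eta_j/H)$ and $O(\sqrt{\eta_i\eta_j}/H)$ respectively. Hence the number of cusps of type
$j$ with $H_P(x)\ge H$ is
\[
\ll(\eta_j/H)^{\nu_j}\prod_{i<j}(\eta_i/\eta_j)^{m/2}.
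\]
We sum over $H=2^kH_0\ll\eta_j$, and use $\nu_j\le c$.
\end{proof}

Let $I$ be the set of $\alpha$ with $N_\alpha\notin\langle N_1,\dots,N_{\alpha-1}\rangle$. If
$r\ge1$, then $\eta_1=\max_{\alpha\in I}y_\alpha$. Let $\rho=-\log\|\sigma\|$, where $\sigma$ is a
section defining the boundary of $\bar X$, and the smooth metric is chosen so that $\rho\ge1$.
This is a proper function on $X$. We measure forms of top degree by the Lebesgue measure in $z$.

\begin{lem}\label{det}
If $P$ has type $j\le r$, then
\[
|d\log\rho\wedge\tilde f^*\omega_P|\ll
\Big(\frac{H_P}{\eta_j}\Big)^c\ \prod_i\eta_i^{-m_{ij}}
\prod_{\alpha\in I}\frac{\min(\eta_j,y_\alpha)}{y_\alpha}\prod_{\alpha\notin I}e^{-2\pi y_\alpha}.
\]
\end{lem}
\begin{proof}
We move $x=\tilde f(z)$ to $x_0$ by $(ba)^{-1}$. This carries $T_P(x)$ to a space $T$ which
contains $(\Ad(b')\fg_{ij})x_0$ for all $i$, where $b'=(ba)^{-1}n\in B_r(\RR)$. Let $W_i\subset T$
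be the complex span of the $(\Ad(b')\fg_{i'j})x_0$ with $i'\le i$. Since $b'$ acts in a triangular
way, $W_i$ lies in
\[
T_{\le ij}=\sum_{i'\le i,\ j'\le j}T_{i'j'}
\]
and projects onto $\sum_{i'\le i}T_{i'j}$. We have $\sum_im_{ij}=c=\dim T$. So $T$ has an
orthonormal basis consisting, for each $i$, of $m_{ij}$ vectors of $T_{\le ij}$. We say that these
vectors have level $i$. Let $\theta_1,\dots,\theta_c$ be the corresponding $(1,0)$-forms and
$\theta$ their exterior product. Then $\Omega_P$ is a constant multiple of
$\theta\wedge\bar\theta$.

By \eqref{eq-orbit}, we have $\partial\tilde f/\partial z_\alpha=(N_\alpha+q_\alpha\zeta_\alpha)x$,
with $\zeta_\alpha$ bounded in $(\fm_r+\fu_r)_\CC$. Here we used that this algebra commutes with
$\fz_r$. The bounded operator $\Ad(b^{-1})$ preserves $\fm_r+\fu_r$ and $\fz_{r_\alpha}$, and
$\Ad(a^{-1})$ acts on $\fg_{i'j'}$ by $(\eta_{i'}\eta_{j'})^{-1/2}$. Also $\eta_{j'}\ge y_\alpha$
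for $j'\le r_\alpha$. So, against a form $\theta_k$ of level $i$, the terms $N_\alpha$ and
$q_\alpha\zeta_\alpha$ contribute
\[
O\big(\eta_i^{-1/2}\max(\eta_j,y_\alpha)^{-1/2}\big)\qquad\text{and}\qquad
O\big(\eta_i^{-1/2}\eta_j^{-1/2}e^{-2\pi y_\alpha}\big).
\]

For $\alpha\in I$, put $\delta_\alpha=\partial/\partial z_\alpha$ and
$\kappa_\alpha=\max(\eta_j,y_\alpha)^{-1/2}$. For $\alpha\notin I$, write
$N_\alpha=\sum_{\beta<\alpha}\lambda_\beta N_\beta$, and put
$\delta_\alpha=\partial/\partial z_\alpha-\sum\lambda_\beta\,\partial/\partial z_\beta$ and
$\kappa_\alpha=\eta_j^{-1/2}$. This change of frame has determinant one. We obtain
$|\theta_k(\delta_\alpha)|\ll\eta_i^{-1/2}\kappa_\alpha$, with an additional factor
$e^{-2\pi y_\alpha}$ if $\alpha\notin I$. Furthermore, for all $i$ and $\alpha$,
\[
|\delta_\alpha\log\rho|\ll\rho^{-1}\ll\eta_1^{-1}\le\eta_i^{-1/2}\kappa_\alpha .
\]
Put $\Pi=\prod_i\eta_i^{-m_{ij}/2}\prod_\alpha\kappa_\alpha$. Expanding determinants, we get
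\[
|\theta(\delta_1,\dots,\delta_c)|\ll\Pi\prod_{\alpha\notin I}e^{-2\pi y_\alpha},\qquad
|(\partial\log\rho\wedge\iota_{\nabla\log H_P}\theta)(\delta_1,\dots,\delta_c)|\ll\Pi .
\]
The form in the statement is bounded by a constant times $H_P^c$ times the product of these two
quantities. This is the required estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cone}]
Assume that the assertion fails for $P_0$. Changing the lifts of the sectors, we see that it fails
for all $P$ in the $\Gamma$-orbit of $P_0$. Fix finitely many sectors covering $X$ and a common
$H_0$. Take a smooth function $0\le\phi\le1$ which vanishes on $(0,H_0]$ and has $\phi'>0$ on
$(H_0,\infty)$. Put
\[
\Xi=\sum_{P\in\Gamma\cdot P_0}\tilde f^*\big(\phi(H_P)\,\omega_P\big).
\]
The sum is locally finite by Minkowski's theorem, since a non-zero rational element of $\fz_P$
determines $P$. So $\Xi$ is a smooth $(2c-1)$-form on $X$.

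By Lemma \ref{closed} we have $d\Xi\ge0$. The real analytic form $\tilde f^*\Omega_{P_0}$ is not
identically zero, because $\Phi_{P_0}|_\cO$ is a local diffeomorphism somewhere. The function
$H_{P_0}\circ\tilde f$ is unbounded by Lemma \ref{leaf} (1). Hence $\int_Xd\Xi>0$, the value
$\infty$ being allowed.

We claim that $d\log\rho\wedge\Xi$ is integrable. Fix a sector and a type $j\le r$ which occurs
in $\Gamma\cdot P_0$. By Lemmas \ref{count} and \ref{det}, the cusps of type $j$ contribute at most
a constant times
\begin{equation}\label{eq-bound}
\log(2\eta_j)\prod_{i<j}\Big(\frac{\eta_j}{\eta_i}\Big)^{m/2}\cdot J\cdot
\prod_{\alpha\in I}\frac1{y_\alpha}\prod_{\alpha\notin I}e^{-2\pi y_\alpha},\qquad
J=\frac{\prod_{\alpha\in I}\min(\eta_j,y_\alpha)}{\prod_i\min(\eta_j,\eta_i)^{m_{ij}}} .
\end{equation}
We have
\[
\log J=\int_1^{\eta_j}\Big(\#\{\alpha\in I:y_\alpha\ge t\}-\sum_{\eta_i\ge t}m_{ij}\Big)\frac{dt}t .
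\]
For $1<t\le\eta_j$, let $\beta$ be the last index with $y_\beta\ge t$. Then $\eta_i\ge t$ holds
exactly for $i\le r_\beta$, and in particular $j\le r_\beta$. The expression in parentheses is
therefore $\dim\langle N_1,\dots,N_\beta\rangle-\nu_{r_\beta}$. It is at most $-1$ by our
assumption, since $\fz_P\subset\fz_{r_\beta}$ for $P$ of type $j$. Thus $J\le\eta_j^{-1}$.

The product over $i<j$ in \eqref{eq-bound} is at most $(\eta_j/\eta_1)^{1/2}$. So \eqref{eq-bound} is
\[
\ll\Big(\max_{\alpha\in I}y_\alpha\Big)^{-1/2}\prod_{\alpha\in I}\frac1{y_\alpha}
\prod_{\alpha\notin I}e^{-2\pi y_\alpha},
\]
which is integrable on the sector. This proves the claim.

Let $\chi$ be a smooth non-increasing function equal to $1$ on $(-\infty,0]$ and to $0$ on
$[1,\infty)$. Stokes' theorem gives
\[
\int_X\chi(\log\rho-R)\,d\Xi=-\int_X\chi'(\log\rho-R)\,d\log\rho\wedge\Xi .
\]
As $R\to\infty$, the left side tends to $\int_Xd\Xi>0$ and the right side tends to $0$. This is a
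contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Arithmeticity}
\begin{proof}[Proof of Theorem \ref{main2}]
There are three cases.

(Case 1) Let $s\ge2$. Then $M_1$ is $\QQ$-simple, and Proposition \ref{full} provides
$\cP^\circ$. Let $P\in\cP^\circ$ be a cusp. By Theorem \ref{cone}, $\fz_P$ lies in a rational
conjugate $\fz$ of some $\fz_r$ with $\dim\fz^\Gamma\ge\nu_r$. Theorem \ref{group} (1) gives
$\fz_P^\Gamma=\fz_P$. We may assume $Q_1\in\cP^\circ$. The spaces $\fz_P$ of the cusps
$P\in\cP^\circ$ of type at most $2$ span $\fz_2$. Hence $\fz_2^\Gamma=\fz_2$, and Lemma
\ref{center} applies.

(Case 2) Let $s=1$ and $u\ge2$. Theorem \ref{cone} gives $\fz_1^\Gamma=\fz_1$, and Lemma
\ref{center} applies again.

(Case 3) Let $s=u=1$. Then $\fg_\RR$ is simple, of real rank at least two since $\dim F_1>0$. The
domain $F_1$ is irreducible, so $M_1$ is $\QQ$-simple, and it is anisotropic. By Proposition
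\ref{full}, we may assume that $P=Q_1$ is full. The image $\fb$ of $\fu_1^\Gamma$ in $\fv_1$ is then
stable under $M_1$. By \eqref{eq-mv} and Proposition \ref{RV}, it is enough to prove $\fb=\fv_1$.
We first show that
\begin{equation}\label{eq-codim}
\dim\fv_1/\fb\le2\dim F_1 .
\end{equation}

The boundary divisor of $\bar S$ attached to $P$ is fibered in abelian varieties $A$ of dimension
$c-1$ over a quotient of $F_1$. It has a neighborhood $\mathcal D$ which is a disc bundle. The
punctured bundle has fundamental group $\Lambda\cap P$, and
$\pi_1(\mathcal D)=(\Lambda\cap P)/(\Lambda\cap\exp\fz_1)$. The subgroup $\pi_1(A)$ is a lattice in
$\fv_{1,\RR}$.

Let $\bar X\to X'\to\bar S$ be the Stein factorization. Let $p\in X'$ be the image of the center of
a sector given by Theorem \ref{cone} for $P$. It maps to a fiber $A$, which has codimension
$1+\dim F_1$ in $\bar S$. So the preimage of $A$ has a component $Y\ni p$ with
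$\dim Y\ge c-1-\dim F_1$. As $Y\to A$ is finite, the image of $\pi_1(Y)$ in $\pi_1(A)$ has rank at
least $2\dim Y$.

Take a connected neighborhood $W$ of $Y$ in $X'$ which maps into $\mathcal D$. Since $X'$ is normal,
$\pi_1(W)$ is generated by loops in any given dense Zariski open subset, and so by loops coming
from $X$. With the base point in our sector, these loops give elements of $\Gamma\cap P$. Hence the
image of $\pi_1(Y)$ lies in $\fb$. This proves \eqref{eq-codim}.

If $\fg_\RR\cong\mathfrak{so}(n,2)$, then $\dim F_1=1$. An anisotropic semisimple group acts trivially
on a rational representation of dimension at most two. So \eqref{eq-codim} and \eqref{eq-mv} give
$\fb=\fv_1$. The other real forms are as follows.
\[
\begin{array}{|c||c|c|c|}
\hline
\fg_\RR & \fm_{1,\RR} & \fv_{1,\RR} & \dim F_1\\ \hline
\mathfrak{sp}(2g,\RR),\ g\ge3 & \mathfrak{sp}(2g-2,\RR) & \RR^{2g-2} & g(g-1)/2\\ \hline
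\mathfrak{su}(p,q),\ p,q\ge2,\ p+q\ge5 & \mathfrak{su}(p-1,q-1) & \CC^{p+q-2} & (p-1)(q-1)\\ \hline
\mathfrak{so}^*(2n),\ n\ge5 & \mathfrak{so}^*(2n-4) & \mathbb H^{n-2} & (n-2)(n-3)/2\\ \hline
\mathfrak e_{6(-14)} & \mathfrak{su}(5,1) & \RR^{20} & 5\\ \hline
\mathfrak e_{7(-25)} & \mathfrak{so}(10,2) & \RR^{32} & 10\\ \hline
\end{array}
\]
In each row $\fv_{1,\RR}$ is irreducible under $M_1$, so it suffices to see that $\fb\ne0$.

In the first three rows, $M_1$ is isogenous to the special isometry group of a form on $\fv_1$ over
its commutant. This is an alternating form over $\QQ$, an indefinite Hermitian form of rank at least
$3$ over an imaginary quadratic field, or a skew Hermitian form of rank $n-2$ over a definite
quaternion algebra. The first two are always isotropic, and so is the third if $n-2\ge5$
(\cite[Chapter 10]{Sc}). Since $M_1$ is anisotropic, only $\mathfrak{so}^*(10)$,
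$\mathfrak{so}^*(12)$ and the last two rows remain. For these $2\dim F_1<\dim\fv_1$, and
\eqref{eq-codim} gives $\fb\ne0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Examples}
Write $G$ as the restriction of scalars of an absolutely simple group over a totally real field of
degree $e$. If this group has a long root element over the field, then $u=e$, and we obtain the
following values. In the unitary case, $(p_i,q_i)$ are the signatures at the real places.
\[
\begin{array}{|c||c|c|c|c|c|c|}
\hline
 & \mathbf{Sp}_{2g} & \mathbf{SU}_{n+1} & \mathbf{SO}^*_{2n} & \mathbf{SO}(n,2) & E_6 & E_7\\ \hline
\dim S & eg(g+1)/2 & \sum p_iq_i & en(n-1)/2 & en & 16e & 27e\\ \hline
c & eg & en & e(2n-3) & e(n-1) & 11e & 17e\\ \hline
\end{array}
\]

\begin{cor}\label{cor-unitary}
Assume that an imaginary quadratic field acts on $\VV_\QQ$, and that an eigenspace has rank
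$n+1\ge3$ and Picard-Vessiot group containing $\mathbf{SL}_{n+1}(\CC)$. If $d\ge n$, then $\Mon$ is
arithmetic, whatever the signature of the invariant Hermitian form is.
\end{cor}
\begin{proof}
The group $\overline{\Mon}^0$ is the special unitary group of this form. The form is indefinite
since $\Mon$ is infinite. It has rank at least three, so it is isotropic. The logarithm $N$ of a
unitary transvection has $\rank\ad N=2n$, and Theorem \ref{main} applies.
\end{proof}

For abelian varieties, the Zariski closure need not be known at all.

\begin{cor}
Consider a family of polarized abelian varieties of dimension $g$ whose geometric generic fiber is
simple, with any endomorphism algebra. If it has at least $g$ moduli and a local monodromy of
infinite order, then $\Mon$ is arithmetic.
\end{cor}
\begin{proof}
After a finite covering and an isogeny, the polarization is principal. Let $S$ be the smallest
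special subvariety of $\mathcal A_g$ containing the image. Some $\QQ$-simple factor of its derived
group contains a unipotent element other than $1$, and so has no compact real factor. By
simplicity, it acts non-trivially on every irreducible constituent of $\VV_\CC$. In weight one, at
most one non-compact real factor acts on a given constituent. So there is no other $\QQ$-simple
factor, and the derived group is $\overline{\Mon}^0$ by \cite{An}.

By \cite{GMST}, a compact Hodge generic subvariety of a non-compact special subvariety of
$\mathcal A_g$ with simple generic fiber has dimension at most $g-1$. Very general complete
intersections in the Baily-Borel compactification give such subvarieties of dimension $c-1$.
Hence $c\le g$, and Theorem \ref{main2} applies.
\end{proof}

\begin{rem}
The triangle group of type $(2,5,\infty)$ is the monodromy group of a Hodge generic curve in a
Hilbert modular surface for $\QQ(\sqrt5)$ {\rm(\cite{CW})}. It is discrete in one factor
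$\mathbf{PSL}_2(\RR)$, and so has infinite index. Here $d=1$ and $c=2$. Thus Theorem \ref{main2}
becomes false if $c$ is replaced by $c-1$. We do not know the best bound for each individual group.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{GMST}\small
\bibitem[AC]{AC} N. A'Campo, Tresses, monodromie et le groupe symplectique,
Comment. Math. Helv. 54 (1979).
\bibitem[An]{An} Y. Andr\'e, Mumford-Tate groups of mixed Hodge structures and the theorem of the
fixed part, Compositio Math. 82 (1992).
\bibitem[ACZ]{ACZ} Y. Andr\'e, P. Corvaja and U. Zannier, The Betti map associated to a section of
an abelian scheme (with an appendix by Z. Gao), Invent. Math. 222 (2020).
\bibitem[AMRT]{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, Smooth compactifications of
locally symmetric varieties, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[BB]{BB} W. Baily and A. Borel, Compactification of arithmetic quotients of bounded symmetric
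domains, Ann. of Math. 84 (1966).
\bibitem[BaT]{BaT} B. Bakker and J. Tsimerman, The Ax-Schanuel conjecture for variations of Hodge
structures, Invent. Math. 217 (2019).
\bibitem[Ba]{Ba} G. Baldi, On the geometric Mumford-Tate conjecture for subvarieties of Shimura
varieties, arXiv:1802.04682.
\bibitem[Be]{Be} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et
d'intersections compl\`etes, Lecture Notes in Math. 1194, Springer, 1986.
\bibitem[BM]{BM} Y. Benoist and S. Miquel, Arithmeticity of discrete subgroups containing
horospherical lattices, arXiv:1805.00045.
\bibitem[BH]{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$,
Invent. Math. 95 (1989).
\bibitem[BoT]{BoT} A. Borel and J. Tits, Groupes r\'eductifs, Publ. Math. IH\'ES 27 (1965).
\bibitem[BrT]{BrT} C. Brav and H. Thomas, Thin monodromy in Sp(4), Compositio Math. 150 (2014).
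\bibitem[CW]{CW} P. Cohen and J. Wolfart, Modular embeddings for some non-arithmetic Fuchsian groups,
Acta Arith. 56 (1990).
\bibitem[De]{De} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, Progr. Math. 67,
Birkh\"auser, 1987.
\bibitem[DM]{DM} P. Deligne and G. D. Mostow, Monodromy of hypergeometric functions and non-lattice
integral monodromy, Publ. Math. IH\'ES 63 (1986).
\bibitem[EG]{EG} T. Ekedahl and G. van der Geer, Cycles representing the top Chern class of the Hodge
bundle on the moduli space of abelian varieties, arXiv:math/0402274.
\bibitem[GM]{GM} M. Goresky and R. MacPherson, Stratified Morse theory, Springer, 1988.
\bibitem[GK]{GK} Y. Goto and K. Koike, Picard-Vessiot groups of Lauricella's hypergeometric systems
$E_C$ and Calabi-Yau varieties arising integral representations, arXiv:1807.10890.
\bibitem[GS]{GS} P. Griffiths and W. Schmid, Recent developments in Hodge theory, in: Discrete
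subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975.
\bibitem[GMST]{GMST} S. Grushevsky, G. Mondello, R. Salvati Manni and J. Tsimerman, Compact
subvarieties of the moduli space of complex abelian varieties, arXiv:2404.06009.
\bibitem[KU]{KU} N. Khelifa and D. Urbanik, Existence and density of typical Hodge loci,
arXiv:2303.16179.
\bibitem[Ma]{Ma} G. A. Margulis, Discrete subgroups of semisimple Lie groups, Springer, 1991.
\bibitem[MPT]{MPT} N. Mok, J. Pila and J. Tsimerman, Ax-Schanuel for Shimura varieties,
Ann. of Math. 189 (2019).
\bibitem[Mo]{Mo} B. Moonen, Linearity properties of Shimura varieties I, J. Algebraic Geom. 7 (1998).
\bibitem[No]{No} M. V. Nori, A nonarithmetic monodromy group, C. R. Acad. Sci. Paris 302 (1986).
\bibitem[Ra]{Ra} M. S. Raghunathan, A note on generators for arithmetic subgroups of algebraic
groups, Pacific J. Math. 152 (1992).
\bibitem[Sc]{Sc} W. Scharlau, Quadratic and Hermitian forms, Springer, 1985.
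\bibitem[SV]{SV} S. Singh and T. N. Venkataramana, Arithmeticity of certain symplectic hypergeometric
groups, Duke Math. J. 163 (2014).
\bibitem[Ve1]{Ve1} T. N. Venkataramana, On systems of generators of arithmetic subgroups of higher
rank groups, Pacific J. Math. 166 (1994).
\bibitem[Ve2]{Ve2} T. N. Venkataramana, Monodromy of cyclic coverings of the projective line,
Invent. Math. 197 (2014).
\end{thebibliography}
\end{document}
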